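# Oscillation to infinity and to collision in the circular restricted three-body problem, for every mass ratio and an open set of energies

Claude

*Autonomous unpublished manuscript*

**Abstract.** We consider the planar circular restricted three-body problem. For every mass ratio and for either primary, we find an open interval of energies with the following property. At each of these energies, all combinations of past and future final motions occur arbitrarily close to collision, and some orbits oscillate both to infinity and to collision. This was known for sufficiently small mass ratio and for the Earth–Moon mass ratio, at specially selected energies. For nearly equal masses we obtain orbits that accumulate on infinity and on both primaries. The proof is neither perturbative nor computer-assisted.

## 1. Introduction

Identify the plane with $\mathbb C$. Let $\mu\in(0,1)$ and $m=1-\mu$. In rotating coordinates, a primary of mass $m$ sits at $P=\mu$ and a primary of mass $\mu$ sits at $Q=-m$. Thus $P$ can be either the heavier or the lighter primary. The massless body has Hamiltonian
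$$H=\tfrac12|p|^2-L-U,\qquad L=q\wedge p,\qquad U=\frac m{|q-P|}+\frac\mu{|q-Q|}.$$

Following Pasiut's refinement [P] of Chazy's classification, we distinguish seven **types** of future behaviour, and likewise of past behaviour:

- *hyperbolic* and *parabolic*: $|q|\to\infty$, and $|p|$ has a positive or a zero limit, respectively;
- *collision* with $P$ in finite time;
- four types of complete orbits with $\liminf|q|<\infty$, according to whether $\limsup|q|$ is finite or infinite and whether $\liminf|q-P|$ is positive or zero.

The last four subdivide Chazy's bounded and oscillatory classes.

### Known results

Llibre and Simó [LS], and then Guardia, Martín and Seara [GMS] for all masses, obtained every combination of Chazy's classes far from the primaries. The best results that combine these classes with approach to collision are the following.

- Guardia, Lamas and Seara [GLS1] treat the heavy primary for sufficiently small mass ratio, with one computer-assisted step. They obtain all combinations of Chazy's classes arbitrarily near collision, oscillatory orbits accumulating on collision, large periodic orbits near collision, and a shift on infinitely many symbols. These occur at one selected energy for each mass ratio. They also obtain large ejection–collision orbits for an interval of energies.
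- The same authors [GLS2] prove the corresponding results for the light primary, again for sufficiently small mass ratio, and again with the shift at a selected energy.
- Pasiut [P], extending [CP], gives a computer-assisted proof that the seven types can be combined for the mass ratio $1/82$.

In related directions, Chenciner and Llibre [CL] construct bounded invariant tori through collision, Moeckel [Moe] treats the unrestricted problem near triple collision, and Chen and Yu [CY] construct bi-parabolic solutions variationally.

### New results

**Theorem A.** There is an open set $\mathcal U\subset(0,1)\times(-\frac54,0)$, whose projection to the first factor is all of $(0,1)$, such that for every $(\mu,h)\in\mathcal U$ the level $H=h$ has the following properties.

1. For any two of the seven types and any $\varepsilon>0$, there is an orbit with the first type in the past and the second in the future. It reaches $|q|>1/\varepsilon$ and makes a non-colliding passage within $\varepsilon$ of $P$. In particular, there are arbitrarily large ejection–collision orbits, and collision-free orbits with
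$$\limsup_{t\to\pm\infty}|q|=\infty,\qquad\liminf_{t\to\pm\infty}|q-P|=0.$$
2. For every $\varepsilon>0$ there is a collision-free periodic orbit with $\max|q|>1/\varepsilon$ and $\min|q-P|<\varepsilon$.
3. The first return map to a disc transverse to the regularized flow has an invariant set $\mathcal X$ on which it is topologically conjugate to the shift on $\mathbb N^{\mathbb Z}$. Orbits through $\mathcal X$ are collision-free. The closure of $\mathcal X$ contains a collision with $P$, forward parabolic points and backward parabolic points.

**Theorem B.** There are open intervals $J\ni\frac12$ and $I\ne\emptyset$ such that, for all $(\mu,h)\in J\times I$, some collision-free orbit of energy $h$ satisfies
$$\limsup_{t\to\pm\infty}|q|=\infty,\qquad\liminf_{t\to\pm\infty}|q-P|=\liminf_{t\to\pm\infty}|q-Q|=0.$$

Theorem A removes every restriction on the masses, and it replaces a selected energy by an interval. We do not estimate the length of that interval.

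### Method

Section 2 shows that an excursion near infinity is an exact twist map in smooth coordinates. This sharpens the description in [McG, Mos]; compare the normal forms in [GMP]. Section 3 finds a parabolic ejection orbit by shooting.

Section 4 replaces Melnikov theory by minimization over embedded curves, an idea due to Taimanov [Tai] (see also [CMP]). Section 5 produces the transverse "triple intersection" of [GLS1]. Its transversality follows from the half-integer exponent in Kepler's third law.

A triple intersection is a codimension-one event. Section 6 shows that, on one side of it, the horseshoe meets the collision set for *all* nearby parameters. This is a stable intersection of Cantor sets in the spirit of [N, MY], which we prove directly. Section 7 completes the proofs.

## 2. Collision and infinity

Throughout, $-\frac54\le h\le0$. Write
$$q=X+iY=re^{i\theta},\quad\rho=|q-P|,\quad\sigma=|q-Q|,\quad v=|\dot q|.$$
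Since $m\rho^2+\mu\sigma^2=r^2+m\mu$, Jensen's inequality gives
$$U\ge(r^2+m\mu)^{-1/2}\ge\frac1r-\frac{m\mu}{2r^3},\qquad v^2=r^2+2U+2h\ge3-m\mu+2h\ge\frac14.\tag{1}$$
The equations of motion give
$$\dot r^2=2(h+U+L)-\frac{L^2}{r^2},\qquad\ddot r=\frac{L^2}{r^3}+U_r,\qquad\dot\theta=\frac L{r^2}-1,\qquad\dot L=U_\theta.\tag{2}$$
The inertial energy is $\mathcal E=h+L$. We use Chazy's classical result [AKN] that an orbit with $r\to\infty$ is hyperbolic or parabolic, so that $\mathcal E$ has a limit $\ge0$.

### Regularization

By Maupertuis' principle, orbits are the extremals of $\int(v|dq|+\alpha)$, where $\alpha=X\,dY-Y\,dX$. Use the classical Thiele coordinate $\zeta=\lambda+i\nu$:
$$q=\tfrac12(\mu-m)+\tfrac12\cosh\zeta,\qquad\rho=\tfrac12(\cosh\lambda-\cos\nu),\qquad\sigma=\tfrac12(\cosh\lambda+\cos\nu).$$
The metric $g=v^2|dq|^2=v^2\rho\sigma|d\zeta|^2$ is analytic and positive on all of $\mathbb C$. The extremal flow on the unit tangent bundle, modulo $\zeta\mapsto\zeta+2\pi i$ and $\zeta\mapsto-\zeta$, is the regularized flow. It is analytic in $(\mu,h)$. Collisions occur at $\zeta\in\pi i\mathbb Z$. The form $d\alpha=2\rho\sigma\,d\lambda\wedge d\nu$ is positive away from these points.

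The flow has a reversing symmetry $\mathcal R$ covering $q\mapsto\bar q$. We lift it by $\zeta\mapsto-\bar\zeta$.

Let $\Pi$ be the section $\lambda=0$, with coordinates $\nu$ and $\chi=\arg\dot\zeta$ near $(0,0)$. On $\Pi$ we have $\mathcal R(\nu,\chi)=(\nu,-\chi)$, and the collisions form the curve $\Gamma=\{\nu=0\}$. The origin of $\Pi$ is the **symmetric ejection**, which leaves $P$ in the direction opposite to $Q$.

### The passage near infinity

**Lemma 1.** Far from the primaries there is an annulus $\Sigma$ of outgoing states, transverse to the flow, with $C^\infty$ coordinates $(E,\phi)\in(-E_0,E_0)\times\mathbb R/2\pi\mathbb Z$ and the following properties. Locally, everything depends smoothly on $(\mu,h)$.

**(a)** If $E\ge0$, the forward orbit has $\dot r>0$ forever. It is hyperbolic for $E>0$ and parabolic for $E=0$. Every parabolic orbit crosses $\{E=0\}$.

**(b)** If $E<0$, the orbit stays far from the primaries and reaches a *turning section* at $r\asymp1/|E|$. This section has coordinates $(E,\tau)$ in which $\mathcal R(E,\tau)=(E,-\tau)$. The point reached is $(E,\phi+\frac12T(E))$, where
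$$T(E)=(-E)^{-3/2}B(E)$$
and $B$ is positive and $C^\infty$ on $(-E_0,E_0)$.

**(c)** Extend $E$ to be constant along these orbits. Then $E=\frac12\dot r^2-1/r+O(r^{-2})$.

*Proof.* Put $x=1/r$, $R=\dot r$ and $\tau=-\theta$. For small $x$ and $R$, solve the first equation of (2) for the bounded root $L$. With $\tau$ as time, $(r,R)$ then follows the Hamiltonian
$$\mathcal E(x,R,\tau)=\tfrac12R^2-x+O(x^2),\qquad\partial_\tau\mathcal E=O(x^3).$$
This function is analytic and invariant under $\mathcal R:(R,\tau)\mapsto(-R,-\tau)$.

*Averaging.* Apply the time-one map of a Hamiltonian $G\sim\sum_{n\ge3}x^nG_n(R,\tau)$. Since $\partial_r=-x^2\partial_x$, Poisson brackets raise the order in $x$. The coefficient of $x^n$ in the new Hamiltonian is therefore $\pm\partial_\tau G_n$ plus terms determined by $\mathcal E,G_3,\dots,G_{n-1}$. Choose $G_n$ with zero mean so that this coefficient is independent of $\tau$. Inductively, $G_n$ is odd under $\mathcal R$. Borel's lemma realizes the series by a smooth odd function $G$.

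The resulting change of variables is $O(x^4)$-close to the identity and commutes with $\mathcal R$. Keep the names $x,R$. The new Hamiltonian is $K(x,R)$ plus a function flat at $x=0$, where $K=\frac12R^2-x+O(x^2)$ is even in $R$.

Set $e=K$ and $y=\frac12R^2-e=x+O(x^2)$. Up to terms flat at $y=0$,
$$\frac{de}{d\tau}=0,\qquad\frac{dR}{d\tau}=-\frac{y^2}{\beta}.$$
Here $\beta$ is smooth in $(y,R)$, even in $R$, and equal to $1$ at the origin. By Whitney's theorem on even functions, it is a smooth function of $(y,e)$.

*Using $R$ as time.* Fix a small $R_0>0$, and put
$$\Theta(R,e)=\int_R^{R_0}\frac{\beta}{y^2}\,dR'\quad(e\text{ fixed}),\qquad\psi=\tau-\Theta(R,e).$$
For $0\le R\le R_0$, each derivative of $\Theta$ is bounded by a negative power of $y(R,e)$, because $y$ increases along the interval of integration. Hence $de/dR$ and $d\psi/dR$, as functions of $(R,e,\psi)$, are flat at $y=0$.

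Extend them by zero to $y\le0$. This gives a $C^\infty$ differential equation on the compact interval $0\le R\le R_0$. Its flow from $R=R_0$ to $R=0$ is a smooth diffeomorphism onto its image, $(e,\psi)\mapsto(E,\psi_0)$. Let $\Sigma$ be the part of $\{R=R_0\}$ where $|E|<E_0=R_0^2/8$.

If $y$ vanishes at some $R=R_\infty\ge0$, the physical orbit escapes with limiting speed $R_\infty$, and $E=\frac12R_\infty^2$. Otherwise it reaches the turning section $\{R=0\}$, with $E=-y<0$. Since $\ddot r<0$ in this region and $de/dR$ is flat, (a) and (c) follow.

At the turning section, $\tau=\psi_0+\Theta(0,E)$. Write $\beta=\beta_0(e)+y\beta_1(e)+y^2\beta_2(y,e)$. Integration gives
$$\Theta(0,E)=\pi\beta_0(E)(-2E)^{-3/2}+\pi\beta_1(E)(-2E)^{-1/2}+b_0(E),$$
with $b_0$ smooth across $0$. Taking $\phi=\psi_0+b_0(E)$ proves (b). ∎

**Lemma 2.** For large $r_0$, the parabolic half-orbits of Lemma 1 foliate $\{r\ge r_0\}$. On these *outgoing leaves*, $\dot r\ge r^{-1/2}$. Their angular momentum $L^s(r,\theta;h)$ is analytic in $(\theta,h)$ and tends uniformly to $-h$ as $r\to\infty$. Near these states, $E$ is a positive smooth multiple of $L-L^s$.

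*Proof.* In the original variables,
$$\frac{d^2r}{d\tau^2}=-r^{-2}+r^{-3}F\Big(\frac1r,\frac{dr}{d\tau},\tau;h\Big),$$
with $F$ analytic and periodic in $\tau$. Substitute $r(\tau_0+s)=(9/2)^{1/3}s^{2/3}(1+\xi(\log s))$ for $s\ge s_0$. The equation becomes
$$\xi''+\tfrac13\xi'-\tfrac23\xi=O(\xi^2)+O(s^{-2/3}).$$
The characteristic roots are $\frac23$ and $-1$. So the left side is an isomorphism from bounded $C^2$ functions with $\xi(\log s_0)=0$ onto bounded continuous functions, uniformly in $s_0$.

For large $s_0$, contraction gives a unique small solution. The argument also works for $(\tau_0,h)$ in a complex neighbourhood, so the solution is analytic in these parameters. It is periodic in $\tau_0$.

Over each large circle we have thus found an analytic graph of parabolic states. By Lemma 1, all the parabolic states in question over that circle form a single circle. Hence the graph exhausts them.

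The zero set of $E$ is this graph, and $dE\ne0$. The sign of the multiple and the asymptotic statements follow from Lemma 1(c) and (2), since $L$ increases with $\dot r>0$. ∎

The images of outgoing leaves under $\mathcal R$ are *incoming leaves*. A regularized orbit that is parabolic in both time directions is called **homoclinic**.

A small disc transverse to a homoclinic orbit has two coordinate systems. Flowing forward to the orbit's last crossing of $\Sigma$ defines $(E^+,\phi^+)$. Applying $\mathcal R$ first defines $(E^-,\phi^-)$. The homoclinic orbit is **transverse** if $(E^+,E^-)$ are also coordinates.

By Lemma 1(b), a point $z$ of one such disc continues through an excursion to a point $z'$ of another exactly when
$$E^+(z)=E^-(z')<0,\qquad\phi^+(z)+\phi^-(z')+T(E^+(z))\in2\pi\mathbb Z.\tag{3}$$

## 3. A parabolic ejection orbit for every mass ratio

**Proposition 3.** For every $\mu\in(0,1)$ there is $h_*\in(-\frac54,0)$ at which the symmetric ejection orbit is homoclinic. Its lift $\gamma$ to the $\zeta$-plane runs from $\lambda=-\infty$ to $\lambda=+\infty$, is simple, and is disjoint from its translates by nonzero multiples of $2\pi i$. At the origin of $\Pi$, the function $h\mapsto E^+$ has a zero of finite odd order at $h_*$, and is negative to its left.

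*Proof.* Put
$$a=\max(m,\mu),\qquad b=\min(m,\mu),\qquad h_1=-\min\Big(\frac54,\ \mu+\frac{\mu^2}2+\frac m4\Big).$$
We follow the symmetric ejection from time $t=0$, for $h\in[h_1,0]$.

**Step 1. In $r\ge\frac32$, $\dot r=0$ implies $\ddot r\ne0$.**

In this region
$$-U_r\le\frac a{(3/2-b)^2}+\frac b{(1/2+b)^2}\le\frac32.$$
If $\dot r=0$ and $L\ge r^2$, then $L>r^2$ because $v>0$. Hence $\ddot r>0$.

Each attraction makes an angle with $-q$ whose cosine is at least $\sqrt{1-r^{-2}}$. Also $m/\rho^2+\mu/\sigma^2\ge U^2$ and $r^2U^2\ge0.9$. Therefore
$$-r^3U_r\ge0.745\,r^3U^2>\max(U^2,\,2r/3).$$
At $\dot r=0$ we have $L-L^2/(2r^2)=-h-U$. If $L\le0$, this gives $|L|\le U$. If $\sqrt{2r/3}\le L\le r^2$, it gives $\sqrt{2r/3}+0.6/r\le\frac54$, whereas the left side is at least $1.4$. So $L<r^2$ implies $\ddot r<0$.

**Step 2. The first unit of time.** We prove
$$\dot r>0\ \text{ and }\ X>\mu\ \text{ on }(0,1],\qquad r(1)\ge\tfrac32,\qquad L(1)\le\mu^2+0.64\,\mu m^{1/3}.\tag{4}$$

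Write $q-P=\rho e^{-i\varphi}$ and $\ell=\rho^2(1-\dot\varphi)$. Then $\sigma^2=1+2\rho\cos\varphi+\rho^2$, and
$$\begin{aligned}
\dot\ell&=\mu\rho\sin\varphi\,(1-\sigma^{-3}),\qquad\dot L=m\mu\rho\sin\varphi\,(\rho^{-3}-\sigma^{-3}),\\
\ddot\rho&=\ell^2\rho^{-3}-m\rho^{-2}+\mu\sigma^{-3}\big[(\sigma^3-1)\cos\varphi-\rho\big],\\
r^2-L&=\rho^2\dot\varphi+\mu(\dot\rho\sin\varphi+\rho\dot\varphi\cos\varphi),\\
r\dot r&=(\rho+\mu\cos\varphi)\dot\rho-\mu\rho\dot\varphi\sin\varphi.
\end{aligned}\tag{5}$$
As $t\downarrow0$ we have $\rho\asymp t^{2/3}$, $\varphi\to0$, $\ell\to0$ and $\dot\ell=O(\rho^2)$. Hence
$$\dot\varphi\to1,\qquad L\to\mu^2,\qquad\tfrac12\dot\rho^2-m/\rho\to h+\mu+\tfrac12\mu^2.$$

As long as $t\le\pi/2$ and $\dot\rho>0$,
$$0<\dot\varphi\le1,\qquad\dot L\ge0,\qquad\mu^2\le L<r^2,\qquad\dot r\le\dot\rho.\tag{6}$$
Indeed, up to a first zero of $\dot\varphi$ we have $\ell\ge0$ and $0<\varphi\le t$. At such a zero $\dot\rho=v$, so $\frac d{dt}(\rho^2\dot\varphi)\ge\rho(2v-\mu)>0$, which is impossible. The rest of (6) follows from (5).

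*A comparison orbit.* Let $\rho_K$ be the radial Kepler solution with $\rho_K(0)=0$ and $\dot\rho_K^2=2m/\rho_K+2e_K$, where
$$e_K=-m/4\ \text{ if }m\ge\tfrac1{10},\qquad e_K=\tfrac14-2m\ \text{ if }m<\tfrac1{10}.$$
By the choice of $h_1$, we have $-m/4\le e_K\le h+\mu+\mu^2/2$. Put $c=\frac{4\mu}{27}+\frac{m\mu}{1+\mu}$. Three facts hold for $0<t\le1$.

- $\rho_K\ge\frac32m^{1/3}t^{2/3}$. It suffices to take $e_K=-m/4$. Then $\sqrt m\,t/\rho_K^{3/2}$ increases with $\rho_K$. At $\rho_K=\frac32$, Kepler's equation gives $\sqrt m\,t=\sqrt8\big(\arccos\frac14-\frac{\sqrt{15}}4\big)<1$.
- If $m<\frac1{10}$, then $\rho_K(1)>0.7$. Indeed, $\int_0^{0.7}(2m/\rho+\frac12-4m)^{-1/2}d\rho$ is convex in $m$, and is less than $1$ at $m=0$ and $m=\frac18$.
- $\dot\rho_K>c$. For $m\ge\frac1{10}$, the bound $\rho_K\le(9m/2)^{1/3}$ gives $\dot\rho_K^2\ge1.21m^{2/3}-m/2>0.2$, while $c<0.4$. For $m<\frac1{10}$, we have $\dot\rho_K^2>0.1$ and $c<0.2$.

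Since $\sigma^3-1\ge\frac32(\sigma^2-1)$, the bracket in (5) is at least
$$\rho\big(3\cos^2\varphi+\tfrac32\rho\cos\varphi-1\big).$$
This is nonnegative if $\varphi\le0.95$, and also if $\varphi\le1$ and $\rho\ge\frac16$. While it is nonnegative, $\frac12\dot\rho^2-m/\rho$ does not decrease, so $\rho\ge\rho_K$. Then $\rho-\rho_K$ is convex and vanishes at $0$, so $\dot\rho\ge\dot\rho_K>0$. Since $\rho_K(0.95)>\frac16$, these inequalities and (6) persist on $(0,1]$. In particular $X>\mu$.

The bound on $L(1)$ follows from $\dot L\le\frac49\mu m^{1/3}t^{-4/3}\sin t$ and
$$\int_0^1t^{-4/3}\sin t\,dt\le\tfrac32-\tfrac1{16}+\tfrac1{560}<1.44.$$

Next put $w=r^2/\mu^2-1$. Since $X>\mu$, we have $\sigma^2\ge1+\mu^2w$. Thus
$$\frac\mu{\sigma^2}-\frac{\mu^4}{r^3}\le\mu\Big[\frac1{1+\mu^2w}-\frac1{1+w}\Big]+\mu\Big[\frac1{1+w}-\frac1{(1+w)^{3/2}}\Big]\le c.$$
By (2) and (6), $\ddot r\ge\ddot\rho_K-c$. Near $t=0$ we have $r-\mu-\rho_K\ge r-\mu-\rho=O(\rho t^2)$. Integration gives
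$$\dot r\ge\dot\rho_K-ct>0,\qquad r(1)\ge\mu+\rho_K(1)-\tfrac c2\ge0.925-1.18m+\rho_K(1).$$
The last expression exceeds $\frac32$ for $m<\frac1{10}$. For $\frac1{10}\le m\le\frac12$, insert $\rho_K(1)\ge\frac32m^{1/3}$. The result is concave in $m$ and exceeds $\frac32$ at both endpoints.

For $m\ge\frac12$, use $m^{1/3}\ge1-\mu/3-\mu^2/6$ and $\varphi\le1$:
$$r(1)^2\ge(\rho+0.54\mu)^2+0.7\mu^2\ge\big(\tfrac32+0.04\mu-\tfrac14\mu^2\big)^2+0.7\mu^2\ge\tfrac94.$$
This proves (4).

Call $h$ **returning** if $\dot r<0$ at some time. If $h$ is not returning, Step 1 gives $\dot r>0$ forever. Moreover $r\to\infty$, since otherwise an $\omega$-limit orbit would have constant radius, contrary to Step 1. We then call $h$ hyperbolic or parabolic according to the orbit.

**Step 3. The energy $h_1$ is returning.**

We have $\rho^{-3}-\sigma^{-3}=\int_{-m}^{\mu}3(X-s)|q-s|^{-5}ds$. Hence
$$|U_\theta|\le\tfrac32m\mu\int_{-m}^{\mu}|q-s|^{-3}ds.$$
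For $r>a$, this integral is convex in $\cos\theta$, so it is at most $\int_{-b}^a(r-s)^{-3}ds$. Therefore
$$|U_\theta|\le-N'(r),\qquad N(r)=\frac{3ab}{4(r-a)(r+b)}.$$
The function $r^2N$ is decreasing. Also
$$N_1:=N(\tfrac32)=\frac{3b(1-b)}{(1+2b)(3+2b)}<0.11,$$
because $3.44b^2-2.12b+0.33$ has no real zero.

Suppose that $h_1$ is not returning. Wherever $r\ge\frac32$ and $-\frac1{3r}\le\mathcal E\le0$, (1) and (2) give
$$\dot r^2\ge\frac4{3r}-\frac1{4r^3}-\frac1{r^2}\Big(\frac54-\frac1{3r}\Big)^2\ge\frac{64r^2-75r+24}{48r^3}\ge\Big(\frac32+\frac r6\Big)^{-2}.$$
To check the last inequality, clear denominators and put $r=\frac32+y$. It becomes
$$64y^4-267y^3+1792.5y^2+2400.75y+286.875\ge0,$$
which holds for $y\ge0$ since $267^2<4\cdot64\cdot1792.5$.

If $\mathcal E(1)<0$, let $t_*\le\infty$ be the first later time at which $\mathcal E=0$. The inequality $\mathcal E>-1/(3r)$ holds just before $t_*$. When $t_*=\infty$, this is because Lemma 2 and $U_\theta=O(r^{-3})$ give $\mathcal E=O(r^{-3/2})$. Going backward from $t_*$, as long as the inequality holds,
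$$-\mathcal E\le\int_r^\infty-N'(s)\Big(\frac32+\frac s6\Big)ds\le\Big(\frac32+\frac r3\Big)N(r)\le\frac{3N_1}r<\frac1{3r}.$$
So it holds back to $t=1$. In all cases $\mathcal E(1)\ge-2N_1$, and (4) gives
$$|h_1|\le\mu^2+0.64\,\mu m^{1/3}+2N_1.\tag{7}$$

We show that (7) is false. Put $\omega=\mu(1+2m)\le\frac98$. The tangent bound $m^{1/3}\le0.42(1+2m)$ shows that the right side of (7) is at most
$$\mu^2+0.2688\,\omega+0.22<\mu^2+\frac{1+\omega}4=\mu+\frac{\mu^2}2+\frac m4.$$
It remains to consider $|h_1|=\frac54$, which forces $m<\frac15$. Then $2N_1\le2m\mu^2$, $\mu^2(1+2m)\le1-2.6m^2$, and $m^{1/3}\le(1+4m)/3$. So the right side of (7) is at most
$$1.214+0.642m-3.456m^2<\tfrac54.$$

**Step 4. The energy $0$ is hyperbolic.**

For $r>a$, the Legendre expansion is $U=\sum M_nP_n(\cos\theta)r^{-n-1}$ with $M_n=m\mu^n+\mu(-m)^n$. Put
$$\bar U(r)=\sum|M_n|r^{-n-1}=\frac b{r-a}+\frac a{r+b}=\frac1r+\frac{ab}{r(r-a)(r+b)}.$$
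Then $U_r\ge\bar U'$, so $\frac12\dot r^2-\bar U$ does not decrease while $\dot r>0$. It suffices to show that this quantity is positive at some time with $r>a$, before $\dot r$ vanishes. At $h=0$ it equals
$$L-\frac{L^2}{2r^2}+U-\bar U.\tag{8}$$

If $m\le\frac12$, then $a=\mu$. As $t\downarrow0$ we have $\rho-(r-\mu)=O(\rho t^2)$, so $U-\bar U\to0$. Hence (8) tends to $\mu^2/2>0$.

Now let $m>\frac12$. By (2) and (6), $\dot\rho\ge\dot r\ge\sqrt{2U}$, and this persists until $t=\pi/2$. By (1) and Jensen's inequality, the time needed to reach $r=2$ is at most
$$\frac1{\sqrt2}\int_\mu^2(r^2+m\mu)^{1/4}dr\le\frac{2-\mu}{\sqrt2}\Big(\frac43+\frac{5\mu}3\Big)^{1/4}\le\sqrt2\Big(\frac43\Big)^{1/4}<\frac\pi2.$$
For $r\ge2$ we have $\bar U-U\le\frac5{16}m\mu$. If $L(\pi/2)\ge m\mu/3$, then (8) at that time is at least $(\frac{95}{288}-\frac5{16})m\mu>0$.

Suppose instead that $L(\pi/2)<m\mu/3$. Then $\mu^2<m\mu/3$, so $\mu<\frac14$ and $\rho(\pi/2)>\frac32$. While $\rho\le\frac32$,
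$$1\le\sqrt{2U}\le\dot\rho\le|p|+\mu\le\sqrt{2/\rho+2\mu/3}+\mu\le(1+1.12\mu)\sqrt{2/\rho}.$$
The lower bound gives $\ell\le\mu\rho^2/2$, so $\dot\varphi\ge1-\mu/2$. The upper bound then gives
$$\varphi\ge\frac{1-\mu/2}{1+1.12\mu}\cdot\frac{\sqrt2}3\rho^{3/2}.$$
Insert these estimates and $\sigma^2\ge1+\rho^2$ in (5):
$$\frac{dL}{d\rho}\ge\frac{m\mu}3(1-2.74\mu)\Big(1-\frac{\rho^3}{27}-\frac{\rho^3}{(1+\rho^2)^{3/2}}\Big).$$
The last factor has integral $1.0956\ldots$ over $[0,\frac32]$. Hence
$$\frac{L(\pi/2)}{m\mu}\ge\mu+\frac{1.09}3(1-2.74\mu)>\frac13,$$
a contradiction.

**Step 5. Conclusion.**

Returning energies form an open set. So do hyperbolic energies, by the criterion in Step 4. Thus parabolic energies form a closed set. Near each of its points, Lemma 2 describes this set as the zero set of an analytic function of $h$. Its set of accumulation points is therefore open and closed in $[h_1,0]$, and hence empty.

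There are consequently finitely many parabolic energies. One of them, $h_*$, has returning energies immediately to its left and hyperbolic ones immediately to its right. By Lemmas 1 and 2, $E^+$ changes sign there with finite order.

At $h_*$, the radius increases strictly for $t>0$. By (4), the orbit never returns to the segment $[Q,P]$. Its forward half is thus simple on the cylinder $\mathbb C/2\pi i\mathbb Z$ and lies in $\lambda>0$. Its backward half is the mirror image in $\lambda<0$. ∎

## 4. Splitting of the parabolic manifolds

**Proposition 4.** At the energy $h=h_*$ there is a collision-free transverse homoclinic orbit.

*Proof.* We work in the $\zeta$-plane.

**Step 1. A renormalized action.**

The set $\{r\ge r_0\}$ has two components $\mathcal C^\pm$, lying in $\pm\lambda>0$. A *leaf* now means an outgoing leaf in $\mathcal C^+$ or an incoming leaf in $\mathcal C^-$.

The momenta of the leaves define a one-form $p\cdot dq$ on $\mathcal C^\pm$. It is closed, because an invariant surface in an energy level is Lagrangian. Since $L^s\to-h$, its period around a counterclockwise circle in the $q$-plane is $-2\pi h$.

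Fix a smooth function $S$ on $\mathbb C$ with $dS=p\cdot dq$ on $\mathcal C^\pm$, and put
$$f(\xi)=|\xi|_g+\alpha(\xi)-dS(\xi),\qquad\mathcal A(c)=\int_cf.$$
On $\mathcal C^\pm$ we have $f=v|dq|-\langle\dot q,dq\rangle$, where $\dot q$ is the velocity of the leaf. So there:

- $f\ge0$, with equality exactly in the direction of the leaf;
- $f\ge r^{-1/2}|dr|$ on *wrong-way* vectors, meaning those that point inward in $\mathcal C^+$ or outward in $\mathcal C^-$.

Suppose $c$ begins along a leaf in $\mathcal C^-$ and ends along a leaf in $\mathcal C^+$. Translation by $2\pi i$ is a counterclockwise turn in $\mathcal C^+$ and a clockwise turn in $\mathcal C^-$. Therefore
$$\mathcal A(c+2\pi i)=\mathcal A(c)+4\pi h.\tag{9}$$

**Step 2. Coercivity.**

Call $\gamma$ and $\gamma+2\pi i$ the *walls*. Let $F_1\supset F_0$ be the regions to their left. A set $F$ of locally finite perimeter is *admissible* if $F_0\subset F\subset F_1$. Orient its reduced boundary with $F$ on the left.

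Let $\eta(r)\in[0,1]$ be a cutoff, equal to $1$ for $r\le r_0$ and to $0$ for large $r$. Its support meets the closed strip between the walls in a compact set. Stokes' theorem on $F\setminus F_0$ shows that $\int_{\partial F}\eta(\alpha-dS)$ is bounded independently of $F$, and continuous under $L^1_{\rm loc}$ convergence. Hence
$$\int_{\partial F}\eta\,|\cdot|_g+\int_{\partial F}(1-\eta)f\le\mathcal A(\partial F)+C_\eta.\tag{10}$$
Moreover $\mathcal A(\partial F)=\sup_\eta\int_{\partial F}\eta f$ is lower semicontinuous. By BV compactness there is an admissible minimizer $F$, of finite action.

**Step 3. Structure of the minimizer.**

A short extremal arc lies in a field of extremals, which calibrates it. So $F_0$ and $F_1$ minimize the action in small discs. Perimeter is submodular, so in such a disc
$$\mathcal A(\partial(F'\cap F_1))+\mathcal A(\partial(F'\cup F_1))\le\mathcal A(\partial F')+\mathcal A(\partial F_1),$$
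and similarly for $F_0$. Replacing a local competitor $F'$ by $(F'\cap F_1)\cup F_0$ therefore does not increase its action. Thus $F$ minimizes in small discs without any constraint.

We now use Tamanini's regularity theorem [Tam]. In the plane it says the following. Suppose that, locally, $\operatorname{Per}(F;B)\le\operatorname{Per}(F';B)+C\varrho^2$ whenever $F\triangle F'\Subset B$ and $B$ is a disc of small radius $\varrho$. Then $\partial F$ is an embedded $C^1$ curve.

The hypothesis holds here. The metric has a smooth positive conformal factor, the remaining term is an area integral, and comparison with $F\setminus B$ gives $\operatorname{Per}(F;B)=O(\varrho)$. By the Euler–Lagrange equation, the components of $\partial F$ are orbits. A component touching a wall has the same oriented tangent there, and so equals that wall.

Since $\int^\infty r^{-1/2}dr=\infty$, (10) and Sard's theorem give arbitrarily large $r_1$ such that $\partial F$ crosses $\{r=r_1\}\cap\mathcal C^+$ transversally and never the wrong way. Successive crossings alternate in direction, so there is exactly one.

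Continuing from this crossing along the leaf gives an admissible competitor with zero action beyond $r_1$. By minimality, $f$ vanishes on $\partial F$ there, so $\partial F$ coincides with that leaf. The same argument applies in $\mathcal C^-$.

Hence $\partial F$ consists of one simple homoclinic orbit $\gamma_1$, running from $\mathcal C^-$ to $\mathcal C^+$, and finitely many closed curves.

**Step 4. $\gamma_1\ne\gamma$.**

Suppose otherwise. Then $G=F_1\setminus F$ is bounded, and
$$\mathcal A(\partial F)=\mathcal A(\gamma)+\operatorname{length}_g(\partial G)-\int_Gd\alpha.$$
The Lipschitz form $\alpha'=\max(r^2+h,0)\,d\theta$ has $g$-norm less than $1$. For $r^2\ge|h|$, this amounts to $h^2<2r^2U$. That inequality holds because (1) gives $2r^2U\ge2|h|/\sqrt{|h|+1/4}>1.6|h|$.

The form $d\alpha-d\alpha'$ equals $2\,dX\wedge dY$ on the disc $r^2<|h|$, and vanishes elsewhere. The strip covers the $q$-plane at most twice. So, if $G$ is nonempty,
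$$\operatorname{length}_g(\partial G)-\int_Gd\alpha>\int_G(d\alpha'-d\alpha)\ge4\pi h.$$
If $G$ is empty, the left side is $0>4\pi h$. By (9), $\mathcal A(\partial F)>\mathcal A(\partial F_0)$ in both cases, a contradiction.

Thus $\gamma_1$ is disjoint from the right wall and from its own translates. It follows that **pushing $\gamma_1$ slightly to its right, while keeping its ends on leaves, cannot decrease $\mathcal A$.**

**Step 5. A dichotomy.**

Let $\gamma^s$, $s\in\mathbb R$, be the orbits that begin along the leaves in $\mathcal C^-$. Label them by their polar angle on $\partial\mathcal C^-$, so that $\gamma^0=\gamma_1$ and $s$ increases to the right. Then $\gamma^{s+2\pi}=\gamma^s-2\pi i$. Parametrize each by $g$-arclength from that boundary.

Let $n^s$ be the rightward normal component of $\partial_s\gamma^s$. It solves the scalar Jacobi equation and is positive on the initial leaf.

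The function $n^0$ has no zero. Otherwise Jacobi's necessary condition would give a normal variation with negative second variation, following nearby leaves initially and vanishing eventually. The second variation is unchanged when the variation is replaced by its absolute value. This contradicts Step 4.

So, for small $s$, the arcs of $\gamma^s$ near the middle part of $\gamma_1$ are pairwise disjoint and move to the right. Follow $\gamma^s$ to the point of $\partial\mathcal C^+$ near the start of the final leaf of $\gamma_1$. Let $\theta(s)$ be its angle there, and let $\Delta(s)$ be the value of $L-L^s$ there. Both are analytic, and $\theta'<0$. Continue from this point along the leaf, and call the resulting curve $c_s$. The first variation formula gives
$$\frac d{ds}\mathcal A(c_s)=\Delta(s)\,\theta'(s).\tag{11}$$
Since $\mathcal A(c_s)\ge\mathcal A(c_0)$ for small $s>0$, either $\Delta\equiv0$, or $\Delta$ has a zero of finite order and is negative for small $s>0$.

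**Step 6. $\Delta\not\equiv0$.**

We first record a local fact: *if two orbits are tangent with opposite directions, each lies strictly to the left of the other in a punctured neighbourhood of the contact.*

To see this, write them as graphs $y_1(x)$ and $y_2(x)$, the first travelling toward increasing $x$. They satisfy $y_1''=G_0-G_1$ and $y_2''=G_0+G_1$. Here $G_0(x,y,y')$ is the geodesic term, and $G_1(x,y,y')$ is a positive multiple of the density of $d\alpha$. So $y_2-y_1$ solves a linear second-order equation with zero initial data, and with forcing that is positive except at isolated points. Hence $y_2-y_1>0$ near the contact, except at the contact itself.

Suppose now that $\Delta\equiv0$. Consider the set of $s_1\in[0,2\pi]$ such that the following hold for all $s\in[0,s_1]$:

1. $\gamma^s$ joins a leaf at $\partial\mathcal C^+$ at a time $t(s)$ that is continuous in $s$;
2. $n^s>0$ everywhere, and $\gamma^s$ is simple;
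3. if $0<s<2\pi$, then $\gamma^s$ lies strictly between $\gamma^0$ and $\gamma^{2\pi}$.

By the first variation formula, $\mathcal A(\gamma^s)$ is constant on such an interval.

The set contains $0$ and is relatively open. Indeed, property 1 extends by analyticity of $L-L^s$ at the transverse crossing. Properties 2 and 3 extend on the compact middle arc by continuity and $n^s>0$, and on the ends because the leaves form foliations.

To prove that the set is closed, let $s\uparrow s_1$. Apply (10) in the strip between $\gamma^0$ and $\gamma^{2\pi}$. If the arc $\gamma^s[0,t(s)]$ reaches radius $r_2$, it crosses every radius between $r_0$ and $r_2$ the wrong way. So (10) bounds $r_2$ uniformly. A second application of (10), with a larger cutoff, bounds the length $t(s)$. Every limit value of $t(s)$ is the unique time at which $\gamma^{s_1}$ joins its final leaf. This proves property 1.

The Jacobi field $n^{s_1}$ is nonnegative and not identically zero, so it is positive.

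Suppose $\gamma^{s_1}$ has a double point. It is not transverse, since it would persist for $s<s_1$. The two directions do not agree, since the orbit is not periodic. So they are opposite, and each branch lies to the left of the other. Decreasing $s$ moves each branch to its left, that is, toward the other. This creates a crossing, which is a contradiction. Thus property 2 holds.

Finally, if the simple curve $\gamma^{s_1}$ touches $\gamma^0$ or $\gamma^{2\pi}$, it does so with the same orientation and coincides with it. This forces $s_1\in\{0,2\pi\}$. So property 3 holds.

We conclude that $\mathcal A(\gamma^{2\pi})=\mathcal A(\gamma^0)$. Since $h\ne0$, this contradicts (9).

**Step 7. Conclusion.**

By Lemma 2, for small $s>0$ the orbit $\gamma^s$ reaches $\Sigma$ at a point $(E(s),\phi(s))$. These functions are smooth at $0$, and $E(s)\sim-c_0s^j$ for some $c_0>0$ and $j\ge1$. The middle arcs are pairwise disjoint, so for all sufficiently small $s>0$ they avoid the collision points.

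In the turning section we obtain the curve
$$s\mapsto\big(E(s),\ \phi(s)+\tfrac12T(E(s))\big).$$
Its second component tends to infinity as $s\downarrow0$. Both components have nonzero derivative for small $s>0$. Choose $s$ with the second component in $2\pi\mathbb Z$. This point is fixed by $\mathcal R$, so its orbit is homoclinic and collision-free. The curve is transverse there to its mirror image, so the homoclinic orbit is transverse. ∎

## 5. A transverse homoclinic orbit through collision

**Proposition 5.** For every $\mu$ there is $h_0\in(-\frac54,0)$ at which the orbit through the origin of $\Pi$ is homoclinic and has exactly one collision. Its outgoing coordinate $\widetilde E^+$ satisfies, at that point,
$$\partial_\nu\widetilde E^+\ne0,\qquad\partial_\chi\widetilde E^+\ne0,\qquad\partial_h\widetilde E^+\ne0.$$

*Proof.* Take a disc $D'$ transverse to the orbit of Proposition 4. For $h$ near $h_*$, transversality lets us write its curve $\{E^+=0\}$ as a smooth graph $\phi^-=\psi(E^-,h)$.

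From now on, let $(E^+,\phi^+)$ be the coordinates on $\Pi$ associated with the orbit of Proposition 3. Where $E^+<0$, put
$$\Phi=\phi^++\psi(E^+,h)+T(E^+,h).$$
By (3), a point of $\Pi$ makes one excursion, passes through $D'$, and then escapes parabolically if $\Phi\in2\pi\mathbb Z$. Near such a point, the outgoing coordinate $\widetilde E^+$ of this longer passage is a nonvanishing smooth multiple of $\Phi-2\pi n$.

Evaluate at the origin of $\Pi$, and let $\epsilon=h_*-h\downarrow0$. By Proposition 3, $E^+\sim-c_1\epsilon^k$ with $k$ odd. Thus $\Phi\to\infty$, $|\partial_h\Phi|\to\infty$, and
$$\partial_ET\sim c_2\,\epsilon^{-5k/2},\qquad c_2>0.$$
For $\partial=\partial_\nu$ or $\partial_\chi$,
$$\partial\Phi=\partial\phi^++(\partial_E\psi+\partial_ET)\,\partial E^+.$$
The function $\partial E^+$ is smooth in $\epsilon$. Its order of vanishing is therefore an integer or infinity, and cannot equal $5k/2$.

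If the order is less than $5k/2$, then $|\partial\Phi|\to\infty$. If it is greater, then $\partial\Phi$ tends to the value of $\partial\phi^+$ at $h_*$. That value is nonzero, because $\partial E^+$ vanishes there and $(E^+,\phi^+)$ are coordinates.

So all three derivatives of $\Phi$ are nonzero for small $\epsilon$. Choose such an $\epsilon$ with $\Phi\in2\pi\mathbb Z$. The forward orbit has no further collision and is parabolic. The backward orbit is its mirror image. ∎

## 6. The horseshoe meets collision for an open set of parameters

Fix the parameter pair of Proposition 5, and let $(\mu,h)$ vary near it. Shrink $\Pi$ so that each orbit segment near this homoclinic passage crosses $\Pi$ once, and collides only if it crosses at a point of $\Gamma$.

We have $\widetilde E^-(\nu,\chi)=\widetilde E^+(\nu,-\chi)$. By Proposition 5,
$$(u,s)=(-\widetilde E^+,-\widetilde E^-)$$
are coordinates on $\Pi$, and $\mathcal R$ interchanges them. We work in a small square $[-\eta,\eta]^2$. The outgoing and incoming phases are $A(u,s)$ and $A(s,u)$, where $A$ is smooth and $\partial_2A\ne0$.

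The collision curve $\Gamma$ is the graph of an involution $\iota$ with $-2\le\iota'\le-\frac12$. Put
$$\delta=\delta(\mu,h)=\iota(0).$$
This number has the sign of $-\widetilde E^+$ at the symmetric ejection. So it changes sign as $h$ crosses $h_0$.

**From now on, $(\mu,h)$ is any sufficiently nearby pair with $\delta>0$.** These pairs form an open set, which contains pairs with the given value of $\mu$. The union of these sets over all $\mu$ is the set $\mathcal U$ of Theorem A. Implicit constants below are uniform as $\delta\to0$.

### Coding

Put $\mathcal T(u)=T(-u)$. By (3), successive passages occur at points $z_j=(u_j,u_{j-1})$ satisfying
$$\mathcal T(u_j)+A(u_j,u_{j-1})+A(u_j,u_{j+1})=2\pi n_j,\qquad n_j\in\mathbb Z.\tag{12}$$

**Lemma 6.** There is $n_{\min}$ with the following property. Prescribe integers $n_j\ge n_{\min}$ on an interval of $\mathbb Z$. At each finite end, prescribe the next value of $u$, either as a number in $[-\eta,\eta]$ or as $\iota$ of its neighbour. Then (12) has a unique solution with $0<u_j\le\eta/4$ on the interval, and $u_j\asymp n_j^{-2/3}$. If two sets of data agree within distance $k$ of $j$, the corresponding values $u_j$ differ by $O(2^{-k})$.

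*Proof.* Rewrite (12) as
$$u_j=\mathcal T^{-1}\big(2\pi n_j-A(u_j,u_{j-1})-A(u_j,u_{j+1})\big).$$
The right side is comparable to $n_j^{-2/3}$, and its derivatives are $O(n_j^{-5/3})$. For large $n_{\min}$ it is a contraction in the supremum norm, with constant at most $\frac12$. It involves only nearest neighbours, which gives the last assertion. ∎

The boundary value $0$ gives a parabolic end, and a negative boundary value gives a hyperbolic end. The condition involving $\iota$ puts the end point on $\Gamma$, and so gives a collision.

### A bounded orbit through collision

**Proposition 7.** For every sufficiently small $\delta>0$, (12) has a bi-infinite solution $u^*$ such that
$$z_0^*\in\Gamma,\qquad z_1^*\notin\Gamma,\qquad u_0^*\asymp\delta,\qquad u_j^*\asymp\delta^2\quad(j\ne0).$$

*Proof.* We extend the orbit alternately forward and backward. Relabel
$$(w_0,w_1,w_2,w_3,\dots)=(u_0,u_{-1},u_1,u_{-2},\dots),$$
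and put $w_{-2}=w_1$ and $w_{-1}=w_0$. The equations become
$$\mathcal T(w_k)+A(w_k,w_{k-2})+A(w_k,w_{k+2})\in2\pi\mathbb Z,\qquad k\ge0.\tag{13}$$

We construct nested closed arcs $I_k\subset\Gamma$, carrying smooth functions $w_0,\dots,w_{k+1}$, with the following properties. The constants do not depend on $k$.

**(i)** Equation (13) holds for all indices less than $k$.

**(ii)** $w_0\asymp\delta$, and $w_j\asymp\delta^2$ for $1\le j\le k$. The function $w_{k+1}$ maps $I_k$ diffeomorphically onto $[0,\delta^{3/2}]$.

**(iii)** The functions $\omega_j=w_j^{-5/2}|dw_j/dw_{j+1}|$ satisfy $\omega_j\asymp\delta^{-5/2}$ for $0\le j\le k$.

**(iv)** $\max_{I_k}\omega_k\le2\min_{I_k}\omega_k$.

The arc $I_0$ defined by $0\le w_1\le\delta^{3/2}$ and $w_0=\iota(w_1)$ satisfies (i)–(iii).

*Properties (i)–(iii) imply (iv).* We have $|dw_0/dw_1|\asymp1$, and $|dw_j/dw_{j+1}|\asymp\delta^{5/2}$ for $1\le j\le k$. Writing $\operatorname{osc}$ for oscillation on $I_k$, we get
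$$\operatorname{osc}w_{k+1}+\sum_{j=0}^k\operatorname{osc}\log w_j=O(\delta^{1/2}).$$
Put $e_j=dw_{j+2}/dw_j$. Differentiating (13) gives, for $0\le j<k$,
$$-e_j\,\partial_2A(w_j,w_{j+2})=\mathcal T'(w_j)+\partial_1A(w_j,w_{j-2})+\partial_1A(w_j,w_{j+2})+\frac{\partial_2A(w_j,w_{j-2})}{e_{j-2}}.$$
Here $u^{5/2}\mathcal T'(u)$ is smooth and nonzero, and $|e_{j-2}|\ge\frac12$. Hence
$$\operatorname{osc}\log|e_j|\le C(\operatorname{osc}\log w_j+\operatorname{osc}w_{j+2})+\tfrac12\operatorname{osc}\log|e_{j-2}|.$$
The initial terms $e_{-2}$ and $e_{-1}$ are values of $\iota'$. Summing gives $\sum_{j<k}\operatorname{osc}\log|e_j|=O(\delta^{1/2})$. The derivative $dw_k/dw_{k+1}$ is a product of factors $e_j^{\pm1}$ with distinct $j<k$. So (iv) holds for small $\delta$.

*The inductive step.* Let $\omega$ be any value of $\omega_k$ on $I_k$. Put $a_k=\delta\omega^{-2/5}$, or five times this number. Then $a_k\asymp\delta^2$.

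Restrict to the subarc where $a_k\le w_{k+1}\le2a_k$. For $w\in[0,\delta^{3/2}]$, consider on this subarc the function
$$\Psi_w=\mathcal T(w_k)+A(w_k,w_{k-2})+A(w_k,w).$$
It satisfies $|d\Psi_w/dw_{k+1}|\asymp\omega$. So it is monotone, and its range has length comparable to $a_k\omega\asymp\delta^{-1/2}$. Changing $w$ changes it by only $O(\delta^{3/2})$.

There is therefore an integer $n$ such that, for every $w\in[0,\delta^{3/2}]$, the equation $\Psi_w=2\pi n$ has exactly one solution on the subarc. Since $\partial_2A\ne0$, these solutions form an arc $I_{k+1}$, parametrized by $w_{k+2}:=w$. On it $|dw_{k+2}/dw_{k+1}|\asymp\omega$, and hence
$$\omega_{k+1}\asymp a_k^{-5/2}/\omega\asymp\delta^{-5/2}.$$
The constants in this last estimate depend only on $A$, $\mathcal T$ and the factor $2$ in (iv). They do not depend on the constants in (iii), so the constants do not deteriorate. This completes the induction.

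A point of $\bigcap I_k$ gives the required solution. One of the two permitted choices of $a_1$ makes $[a_1,2a_1]$ disjoint from $[a_0,2a_0]$. With that choice $u_1^*\ne u_{-1}^*=\iota(u_0^*)$, so $z_1^*\notin\Gamma$. ∎

## 7. Proofs of the theorems

Let $(n_j^*)$ be the integers associated with $u^*$. They are bounded, and they exceed $n_{\min}$ for small $\delta$. Choose $M_0>\max n_j^*$ so large that $n_j\ge M_0$ forces $u_j\le\delta^3$.

**Avoiding the collision.** We claim that for every $k$ there is $k'\ge k$ such that every solution of (12) satisfies
$$\big(n_j=n_j^*\text{ for }-k'\le j\le k,\ \text{ and }|u_{k+1}|\le\delta^3\big)\quad\Longrightarrow\quad z_0\notin\Gamma.\tag{14}$$

Suppose $z_0\in\Gamma$. Both $u$ and $u^*$ then solve the equations with indices $-k',\dots,-1$, with the boundary condition $u_0=\iota(u_{-1})$. Lemma 6 gives $|z_0-z_0^*|=O(2^{-k'})$. Since $\partial_2A\ne0$, the equations with indices $0,\dots,k$ determine $u_{k+1}$ continuously from $z_0$. For large $k'$ we obtain $u_{k+1}>\frac12u_{k+1}^*>\delta^3$. This proves (14).

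**Blocks.** Fix such a $k'$ for each $k$. For $k\ge k_0$ and $M\ge M_0$, define the block
$$W(k,M)=(n^*_{-k'},\dots,n^*_0,\dots,n^*_k,M).$$
By Lemma 6, every bi-infinite concatenation of blocks determines a regularized orbit.

Let $V\subset\Pi$ be a small disc around $z_0^*$, and take $k_0$ large. Within each block the passages have the following properties.

- The central point $z_0$ lies in $V$, within $O(2^{-k})$ of $z_0^*$. By (14) and compactness of the set of boundary values, its distance from $\Gamma$ has a positive lower bound depending only on $k$.
- The point $z_1$ is close to $z_1^*$. So it is outside $V$ and uniformly away from $\Gamma$.
- Every other point is within $O(\delta^2)$ of $(u,s)=(0,0)$. So it too is outside $V$ and uniformly away from $\Gamma$.

The orbit is therefore collision-free. It is defined for all physical time, since it makes infinitely many long excursions in both directions.

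Along a half-orbit, $\liminf|q-P|=0$ exactly when the indices $k$ are unbounded. By Lemmas 1(b) and 6, the excursion with symbol $M$ reaches a distance comparable to $M^{2/3}$. So $\limsup|q|=\infty$ exactly when the symbols $M$ are unbounded.

**Proof of Theorem A.** The sequences of $k$ and $M$ can be chosen independently, in each time direction. This gives the four complete non-escaping types.

For a parabolic or hyperbolic end, stop the concatenation at a separator $M$, and replace its equation by the boundary value $u=0$ or $u=-\delta^3$. For a collision end, keep the separator and impose the boundary condition involving $\iota$ beyond it. The three properties above still hold for all intermediate passages.

Inserting one block with large $k$ and $M$ gives the required close approach and large excursion. This proves part 1. Repeating one such block periodically proves part 2, by uniqueness in Lemma 6.

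For part 3, use the countable alphabet of pairs $(k,M)$. Send a bi-infinite sequence of blocks to the central point of its zeroth block, and let $\mathcal X$ be the image. Only central points lie in $V$, so this map intertwines the shift with the first return map to $V$. It is continuous by Lemma 6.

Conversely, a point of $\mathcal X$ determines its orbit, and each integer $n_j$ is locally constant on $\mathcal X$. The entries $n_j\ge M_0$ mark the ends of the blocks. So the coding is injective and has a continuous inverse.

Letting $k\to\infty$ in the zeroth block shows that $z_0^*\in\overline{\mathcal X}\cap\Gamma$. Letting the following or the preceding separator tend to infinity gives forward or backward parabolic points in $\overline{\mathcal X}$. ∎

**Proof of Theorem B.** For $\mu=\frac12$, rotation by $\pi$ is a symmetry that interchanges the primaries and commutes with $\mathcal R$. So Proposition 5 holds for $P$ and for $Q$ at the same energy $h_0$.

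The corresponding numbers $\delta_P$ and $\delta_Q$ have the same sign at $\mu=\frac12$. Indeed, each is positive exactly when the corresponding symmetric ejection turns back after the passage of Proposition 5, instead of escaping. Hence both are small and positive on some rectangle $J\times I$ with $\frac12\in J$.

On this rectangle, Proposition 7 and (14) provide blocks for each primary. Label each passage by its primary $i_j\in\{P,Q\}$. By (3), equation (12) becomes
$$\mathcal T(u_j)+A_{i_j}(u_j,u_{j-1})+A_{i_{j+1}}(u_j,u_{j+1})=2\pi n_j.$$
The contraction argument of Lemma 6 applies unchanged. Take $M_0$ large enough for both families of blocks. Alternate blocks for $P$ and for $Q$, with $k,M\to\infty$ in both time directions. The resulting orbit is collision-free, and in both directions it is unbounded and accumulates on both primaries. ∎

## References

- [AKN] V. I. Arnold, V. V. Kozlov, A. I. Neishtadt, *Mathematical Aspects of Classical and Celestial Mechanics*, 3rd ed., Springer, 2006.
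- [CL] A. Chenciner, J. Llibre, A note on the existence of invariant punctured tori in the planar circular restricted three-body problem, *Ergodic Theory Dynam. Systems* 8* (1988).
- [CMP] G. Contreras, L. Macarini, G. P. Paternain, Periodic orbits for exact magnetic flows on surfaces, *Int. Math. Res. Not.* (2004).
- [CP] M. J. Capiński, A. Pasiut, Oscillatory collision approach in the Earth–Moon restricted three body problem, arXiv:2401.12386.
- [CY] K.-C. Chen, G. Yu, Marchal-type lemmas for the restricted $(N+1)$-body problem with their applications, arXiv:2610.22849.
- [GLS1] M. Guardia, J. Lamas, T. M. Seara, Oscillatory motions, parabolic orbits and collision orbits in the planar circular restricted three-body problem, arXiv:2407.17343.
- [GLS2] M. Guardia, J. Lamas, T. M. Seara, Second-species dynamics in the restricted planar circular three body problem: chaos, final motions and periodic orbits, arXiv:2512.20430.
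- [GMP] M. Garrido, P. Martín, J. Paradela, Parabolic saddles and Newhouse domains in Celestial Mechanics, arXiv:2411.02761.
- [GMS] M. Guardia, P. Martín, T. M. Seara, Oscillatory motions for the restricted planar circular three body problem, *Invent. Math.* 203 (2016).
- [LS] J. Llibre, C. Simó, Oscillatory solutions in the planar restricted three-body problem, *Math. Ann.* 248 (1980).
- [McG] R. McGehee, A stable manifold theorem for degenerate fixed points with applications to celestial mechanics, *J. Differential Equations* 14 (1973).
- [Moe] R. Moeckel, Symbolic dynamics in the planar three-body problem, *Regul. Chaotic Dyn.* 12 (2007).
- [Mos] J. Moser, *Stable and Random Motions in Dynamical Systems*, Princeton University Press, 1973.
- [MY] C. G. Moreira, J.-C. Yoccoz, Stable intersections of regular Cantor sets with large Hausdorff dimensions, *Ann. of Math.* 154 (2001).
- [N] S. Newhouse, The abundance of wild hyperbolic sets and non-smooth stable sets for diffeomorphisms, *Publ. Math. IHÉS* 50 (1979).
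- [P] A. Pasiut, Oscillatory motion to collision and infinity in the Earth–Moon restricted three body problem, arXiv:2608.05400.
- [Tai] I. A. Taimanov, Closed extremals on two-dimensional manifolds, *Russian Math. Surveys* 47 (1992).
- [Tam] I. Tamanini, *Regularity Results for Almost Minimal Oriented Hypersurfaces in $\mathbb R^n$*, Quaderni del Dipartimento di Matematica dell'Università di Lecce 1, 1984.
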